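# The least slope in higher Coleman theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the least slope of the locally analytic overconvergent cohomology of a Shimura variety of abelian type, for every Kostant representative and every $p$-adic weight. The lower bound conjectured by Boxer and Pilloni holds, and at a single tame level it is attained in all weights. We deduce that their small slope conditions are necessary, as well as sufficient, for classicality up to a given slope. We also show that the ordinary locus of the eigenvariety is finite over weight space, and surjective at deep enough tame level.

## 1. Introduction

Coleman proved that an overconvergent modular form of weight $k\ge2$ and slope less than $k-1$ is classical [Co]. The bound is sharp: $\theta^{k-1}$ sends ordinary forms of weight $2-k$ to forms of weight $k$ and slope $k-1$, and these need not be classical. Two facts are involved here. Slopes in weight $2-k$ are non-negative, and the slope $0$ does occur.

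Boxer and Pilloni extended Coleman's theory to the higher coherent cohomology of Shimura varieties [BP1]. In this paper we establish both facts in their setting, for all $p$-adic weights.

### 1.1. Setup

We use the hypotheses and notation of [BP1]. Thus $(G,X)$ is a Shimura datum of abelian type and dimension $d$, the group $G_{\mathbb Q_p}$ is quasi-split, and all levels are neat. We work over a finite extension $F$ of $\mathbb Q_p$ which contains the reflex field and splits $G$. We enlarge it when convenient, and normalize its valuation by $v(p)=1$.

We have subgroups $T\subseteq B\subseteq P_\mu$, with $T$ and $B$ defined over $\mathbb Q_p$, and $M$ is the Levi of $P_\mu$. The positive roots are $\Phi^+=\Phi_M^+\sqcup\Phi^{+,M}$, with half sum $\rho$. The longest element of $W_M$ is $w_{0,M}$, and ${}^MW$ is the set of minimal length representatives of $W_M\backslash W$. Let $G^c$ be the usual quotient of $G$ by a central torus; its centre has the same rank over $\mathbb Q$ and over $\mathbb R$. We write $T^c$ and $T^c(\mathbb Z_p)$ for the images of $T$ and $T(\mathbb Z_p)$.

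Let $T^+$ (resp. $T^{++}$) be the set of $t\in T(\mathbb Q_p)$ with $v(\alpha(t))\ge0$ (resp. $>0$) for all $\alpha\in\Phi^+$. A *slope* is a homomorphism $T(\mathbb Q_p)/T(\mathbb Z_p)\to\mathbb R$, and $\sigma\le\sigma'$ means that this inequality holds on $T^+$. A character $\lambda$ has slope $v(\lambda)=v\circ\lambda$, and is *ordinary* if $v(\lambda)=0$. When slopes are being compared, an algebraic character stands for its slope. A nonempty sum of positive roots has nonzero slope, because $T^{++}\neq\emptyset$.

Let $w\in{}^MW$, let $\kappa\in X^\star(T^c)$ be $M$-dominant, let $\chi$ be a finite order character of $T^c(\mathbb Z_p)$, and let $\nu:T^c(\mathbb Z_p)\to\mathbb C_p^\times$ be continuous. In [BP1] one finds the classical, overconvergent and locally analytic finite slope cohomologies
$$H^i(K^p,\kappa,\chi),\qquad H^i_w(K^p,\kappa,\chi),\qquad H^i_{w,an}(K^p,\nu).$$
We omit the superscript $+,fs$. Each group has a cuspidal variant, and the image of the cuspidal variant is the interior cohomology $\overline H^i$. For $H_w^i$ and $H^i_{w,an}$, the cuspidal groups vanish when $i>\ell(w)$ and the non-cuspidal groups vanish when $i<\ell(w)$ [BP1, Theorems 5.6.1, 5.7.3, 6.7.3].

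For $u\in W_M$ put
$$\sigma_{w,u}(\kappa)=w^{-1}w_{0,M}u(\kappa+\rho)+\rho,\qquad \sigma_w(\kappa)=\sigma_{w,1}(\kappa),\qquad \nu_u=-\sigma_{w,u}(\kappa).$$
By [BP1, Theorems 5.5.1, 6.5.5] there are $T^+$-equivariant spectral sequences
$$E_1^{a,b}=\bigoplus_{w\in{}^MW,\ \ell(w)=a}H_w^{a+b}(K^p,\kappa,\chi)\ \Rightarrow\ H^{a+b}(K^p,\kappa,\chi),\tag{I}$$
$$E_1^{a,b}=\bigoplus_{u\in W_M,\ \ell(u)=a}H^b_{w,an}(K^p,\nu_u\chi)(-\nu_u)\ \Rightarrow\ H_w^{a+b}(K^p,\kappa,\chi),\tag{II}$$
and likewise for cuspidal cohomology. The twist in (II) adds $\sigma_{w,u}(\kappa)$ to all slopes.

The groups of the "$-$" theory of [BP1] are dual to those above, with $t$ adjoint to $t^{-1}$ and with cuspidal and non-cuspidal cohomology exchanged [BP1, Theorems 5.7.2, 6.7.2]. We therefore state our results for the "$+$" theory only.

### 1.2. The least slope

Our main result is the following.

**Theorem 1.2.1.**

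1. **(Lower bound)** *For all $K^p$, $w$, $\nu$ and $i$, every character $\lambda$ of $T^+$ occurring in $H^i_{w,an}(K^p,\nu)$ or $H^i_{w,an}(K^p,\nu,cusp)$ satisfies $v(\lambda)\ge0$.*
2. **(The bound is attained)** *There is a tame level $K_0^p$ with the following property. For all $K^p\subseteq K_0^p$, all $w\in{}^MW$ and all $\nu$, both $H^{\ell(w)}_{w,an}(K^p,\nu)$ and $H^{\ell(w)}_{w,an}(K^p,\nu,cusp)$ contain an ordinary character.*

In algebraic weights, regular or not, the statement is as follows.

**Theorem 1.2.2.** *All slopes of $H^i_w(K^p,\kappa,\chi)$ and $H^i_w(K^p,\kappa,\chi,cusp)$ are $\ge\sigma_w(\kappa)$. If $K^p\subseteq K_0^p$, the slope $\sigma_w(\kappa)$ occurs in both groups for $i=\ell(w)$.*

**Remark 1.2.3.** Theorem 1.2.1(1) is Conjecture 6.8.1 of [BP1]. The inequality in Theorem 1.2.2, which we prove for any finite order character $\chi$ of $T(\mathbb Z_p)$, is their Conjecture 5.9.2. Boxer and Pilloni prove weaker bounds in general [BP1, Theorems 5.9.6, 6.8.3]. They prove the conjectured bounds for interior cohomology in locally algebraic weights [BP1, Theorem 6.10.1]. That argument uses the density of classical points, so it does not reach classes which are torsion over weight space. Their integral theories give the conjectured bound for the modular curve [BP2] and for Siegel varieties [BP3]. As far as we know, part (2) is new even for compact Shimura varieties.

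### 1.3. Classicality

Assume that $\kappa+\rho$ is regular, and let $w\in{}^MW$ be the element for which $-w^{-1}w_{0,M}(\kappa+\rho)$ is dominant. We say that (I) *gives classicality in slope $\sigma$* if, in the slope $\sigma$ part of (I), all differentials vanish on the summand $H^\star_w$ and this summand maps isomorphically onto $E_\infty$. This is the sense in which [BP1, Theorem 5.12.3] identifies overconvergent and classical cohomology. For arbitrary $\kappa$ and $w$ we make the same definition for (II) and its summand $u=1$.

The small slope conditions of [BP1, Definition 5.11.2] are
$$ss^M(\kappa):\ \sigma\not\ge\sigma_{w'}(\kappa)\ \text{ for all } w'\in{}^MW\setminus\{w\},$$
$$ss_{M,w}(\kappa):\ \sigma\not\ge\sigma_{w,u}(\kappa)\ \text{ for all } u\in W_M\setminus\{1\}.$$

**Theorem 1.3.1 (The small slope conditions are optimal).** *Let $K^p\subseteq K_0^p$, let $\chi$ be any nebentypus as in §1.1, and let $\sigma$ be a slope.*

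1. *If $\kappa+\rho$ is regular, then (I) gives classicality in all slopes $\le\sigma$ if and only if $\sigma$ satisfies $ss^M(\kappa)$.*
2. *For any $\kappa$ and $w$, (II) gives classicality in all slopes $\le\sigma$ if and only if $\sigma$ satisfies $ss_{M,w}(\kappa)$.*

*The same holds for cuspidal cohomology. The "if" statements hold at every tame level.*

This confirms the expectation of optimality expressed in [BP1, Remark 1.3.5]. For Hilbert modular forms, classicality under the expected optimal bound is due to Tian and Xiao [TX].

**Example 1.3.2.** An overconvergent Siegel cusp form of genus $g$, scalar weight $k$, finite slope, and $U_p$-slope $<k-g$ is classical [BP1, Remark 1.3.4]. At tame level $K_0^p$, for every $k\ge g+2$, there is one of $U_p$-slope exactly $k-g$ which is not a classical cusp form.

**Remark 1.3.3.** As explained in [BP1, §5.12], the lower bound also allows one to replace "strongly small slope" by "small slope" in the vanishing theorems [BP1, Theorems 1.3.8, 1.3.10].

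**Remark 1.3.4.** We keep both standing hypotheses of [BP1], abelian type and quasi-split at $p$. We do not determine which slopes above the least one occur. Theorem 1.3.1 therefore says that the small slope conditions are the weakest possible among conditions preserved by lowering the slope.

### 1.4. The ordinary locus of the eigenvariety

Let $\mathcal E\to\mathcal W$ be the eigenvariety of [BP1, §6.9], and let $\mathcal E_w^!\subseteq\mathcal E$ be the support of the interior cohomology attached to $w$. Each $t\in T(\mathbb Q_p)$ defines a function on $\mathcal E$.

**Theorem 1.4.1.** *For $t\in T^+$ we have $|t|\le1$ on $\mathcal E$, and the locus $|t|=1$ is open and closed. The ordinary locus $\mathcal E^{ord}$ is finite over $\mathcal W$. If $K^p\subseteq K_0^p$, then $\mathcal E^{ord}\cap\mathcal E^!_w\to\mathcal W$ is surjective for every $w$.*

### 1.5. A toy model: the modular curve

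Near the cusp of the modular curve, the projections of the $U_p$-correspondence satisfy $p_1^\star q=p_2^\star q^p$, so $p_1^\star(dq/q)=p\cdot p_2^\star(dq/q)$. The coefficient of $q^j$ in $\mathrm{Tr}_{p_1}p_2^\star f$ is the residue of $p_2^\star f\cdot p_1^\star(q^{-j}dq/q)$. If $f$ is integral, this is $p$ times the residue of an integral logarithmic form. This explains why the trace can be divided by $p$.

In general we replace Fourier coefficients by Serre duality pairings. Section 2 shows that integral logarithmic forms have integral trace on any smooth projective variety. Section 3 applies this to the correspondences of all powers of a Hecke operator. The relative position of the two pulled back lattices of differentials supplies exactly the conjectured power of $p$. Fakhruddin and Pilloni [FP] estimate traces through Jacobians on explicit integral models. We use instead the logarithmic lattices underlying Temkin's Kähler seminorm [Te], and need no information about models.

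Section 4 reduces Theorem 1.2.1(2) to finding one ordinary class on each connected component of $\mathcal W$. On the identity component we use the well-known fact that the Steinberg representation is ordinary in weight $0$. Section 5 reaches the other components by a trace identity which exchanges a nebentypus at $p$ for level at an auxiliary prime. Section 6 proves Theorem 1.3.1.

## 2. Cohomological preliminaries

### 2.1. Integrality of the trace map

Let $Y$ be a smooth projective $F$-scheme of pure dimension $d$. We use the same letter for its adic space. For a rank one point $y$, let $L_y$ be a completed algebraic closure of $k(y)$. Fibres of sheaves at $y$ are taken over $L_y$.

We call $y$ *divisorial* if the residue field of $L_y$ has transcendence degree $d$ over $\mathbb F_p$. Such a point lies over a generic point of the scheme $Y$. Let $\Lambda_y$ be the $\mathcal O_{L_y}$-submodule of the fibre of $\Omega^1_Y$ generated by the forms $df/f$, where $f$ is a nonzero rational function on the component containing $y$.

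If $h:Y'\to Y$ is generically finite and dominant on components, then $h$ sends divisorial points to divisorial points, and
$$h^\star\Lambda_{h(y')}\subseteq\Lambda_{y'}.\tag{2.1}$$
Let $\omega_Y^\circ\subseteq\Omega_Y^d$ be the subsheaf of forms whose value at every divisorial point $y$ lies in $\bigwedge^d\Lambda_y$.

**Proposition 2.1.1.** *The trace map $\mathrm{tr}_Y:H^d(Y,\Omega^d_Y)\to F$ sends the image of $H^d(Y,\omega_Y^\circ)$ into $\mathcal O_F$.*

*Proof.* The space $|Y|$ is the inverse limit of the special fibres $\mathfrak Y_s$ of the flat projective models $\mathfrak Y$ of $Y$. Write $\mathrm{sp}$ for the projections. Looking at stalks gives $\omega_Y^\circ=\varinjlim \mathrm{sp}^{-1}\mathrm{sp}_\star\omega_Y^\circ$. By [St, Tag 0A37], any class in $H^d(Y,\omega_Y^\circ)$ therefore comes from $H^d(\mathfrak Y_s,\mathrm{sp}_\star\omega_Y^\circ)$ for some model $\mathfrak Y$.

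By the reduced fibre theorem [St, Tag 09IL], there is a finite extension $F'/F$ such that the normalization $\mathfrak Y'$ of $\mathfrak Y_{\mathcal O_{F'}}$ is smooth over $\mathcal O_{F'}$ at every generic point $\eta$ of its special fibre. Let $\omega$ be the relative dualizing sheaf of $\mathfrak Y'$. It satisfies Serre's condition $S_2$ and equals $\Omega^d$ on the smooth locus. Grothendieck duality provides a map $H^d(\mathfrak Y',\omega)\to\mathcal O_{F'}$ which becomes $\mathrm{tr}_{Y_{F'}}$ after inverting $p$.

A section of $\mathrm{sp}_\star\omega_Y^\circ$ pulls back to a section $\theta$ of $\widehat\omega[1/p]$ on the formal completion of $\mathfrak Y'$. Each $\eta$ defines a divisorial point $y$. A uniformizer $\varpi$ of $F'$ is a uniformizer of $\mathcal O_{\mathfrak Y',\eta}$, so every nonzero rational function is a constant times a unit at $\eta$. Hence $\Lambda_y\subseteq\Omega^1_{\mathfrak Y',\eta}\otimes\mathcal O_{L_y}$, and $\theta$ is integral at every $\eta$. Since $\omega/\varpi$ has no embedded points, $\theta$ is a section of $\widehat\omega$.

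Our class thus comes from $H^d(\mathfrak Y'_s,\widehat\omega)=H^d(\mathfrak Y',\omega)$, and its trace lies in $\mathcal O_{F'}\cap F=\mathcal O_F$. ∎

### 2.2. Two lemmas on valuations

**Lemma 2.2.1.** *Let $\mathcal X$ be locally of finite type and partially proper over $F$, and let $f\in\mathcal O^+(\mathcal X)$. Then $\{|f|=1\}$ is open and closed.*

*Proof.* This set meets each affinoid in a rational subset, so it suffices to show that it is stable under specialization. Let $x$ be a rank one point with $|f(x)|=1$, and let $\tilde k$ be the residue field of the valued field $k(x)$. By partial properness, the specializations of $x$ correspond to all the valuation rings of $\tilde k$. The reduction $\bar f\in\tilde k^\times$ lies in each of these rings. It is therefore algebraic over $\mathbb F_p$, and so it is a unit in each of them. ∎

**Lemma 2.2.2.** *Let $L/\mathbb Q_p$ be algebraic, with finite ramification index $r$. There is a constant $c_L$ with the following property. If $u$ is an endomorphism of a finite dimensional $L$-vector space whose nonzero eigenvalues have positive valuation, then $v(\mathrm{tr}\,u^n)\ge v(n)-c_L$ for all $n\ge1$.*

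*Proof.* Write $\det(1-Xu)=1-P(X)$. The coefficients of $P$ lie in $L$ and have positive valuation, hence valuation $\ge1/r$. We have
$$\sum_{n\ge1}\mathrm{tr}(u^n)\frac{X^n}{n}=\sum_{j\ge1}\frac{P(X)^j}{j},$$
so we may take $c_L=\max_{j\ge1}(v(j)-j/r)$. ∎

## 3. Lower bounds on slopes

Fix $w\in{}^MW$ and a level $K_p=K_{p,m,b}$ as in [BP1, §3.5]. Let $S$ be a smooth projective toroidal compactification at level $K^pK_p$ whose boundary $D$ has strict normal crossings. Let $\pi:S\to\mathcal{FL}/K_p$ be the truncated Hodge–Tate period map.

For $t\in T^{++}$, let $Y_t$ be a smooth projective toroidal compactification of the Hecke correspondence of $K_ptK_p$. We choose its cone decomposition fine enough that both projections extend to maps $p_1,p_2:Y_t\to S$.

### 3.1. Support conditions

We recall some geometry from [BP1, §3.3]. The point $w$ of the flag variety has an affine neighbourhood with coordinates $z_\alpha$, for $\alpha\in-w^{-1}\Phi^{+,M}$. Right translation by $t$ multiplies $z_\alpha$ by $\alpha(t)^{-1}$. The set $]C_w[_{r,r'}$ is the product of open discs of radius $|p|^r$ for $\alpha<0$ and of affinoid discs of radius $|p|^{r'}$ for $\alpha>0$. A bar over an index replaces the corresponding discs by their closures.

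For $0<r\le m-1$, the sets $]C_w[_{0,0}$, $]C_w[_{r,0}$ and $]C_w[_{\bar r,0}$ are stable under $K_p$. Put $\mathcal T=\pi^{-1}(]C_w[_{0,0})$ and
$$A_r=\pi^{-1}(]C_w[_{r,0}),\qquad \bar A_r=\pi^{-1}(]C_w[_{\bar r,0}),$$
$$B_r=\pi^{-1}(]C_w[_{0,r}K_p),\qquad \bar B_r=\pi^{-1}(]C_w[_{0,\bar r}K_p).$$
Then $A_r$ and $B_r$ are open, while $\bar A_r$ and $\bar B_r$ are closed in $\mathcal T$. For $r>r'$ we have $A_r\subseteq\bar A_r\subseteq A_{r'}$, and similarly for $B$. Any intersection $\bar A_r\cap\bar B_{r'}$ is closed in $S$, being the preimage of a finite union of translates of the closed set $]C_w[_{\bar r,\bar r'}$.

Fix an integer $s$ with $2\le s\le m-2$. We call $t$ *deep* if $v(\alpha(t))\ge s+1$ for all $\alpha\in\Phi^+$.

**Lemma 3.1.1.** *Let $t$ be deep and $y\in Y_t$. If $p_1(y)$ and $p_2(y)$ lie in $\mathcal T$, then $p_1(y)\in B_{s+1}$ and $p_2(y)\in A_{s+1}$.*

*Proof.* Let $z$ be the period of a lift of $y$ to infinite level. Then $\pi(p_1(y))=zK_p$ and $\pi(p_2(y))=ztK_p$, so both $z$ and $zt$ lie in $]C_w[_{0,0}$. The formula for the action of $t$ on coordinates gives $z\in\,]C_w[_{0,s+1}$ and $zt\in\,]C_w[_{s+1,0}$. ∎

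Put
$$N=A_s\cap B_{s-1},\qquad Z^+=N\cap\bar B_s,\qquad Z^-=N\cap\bar A_{s+1}.$$
These are the supports used to construct the duality pairings in [BP1, Theorems 5.7.1, 6.7.1]. In order to clear denominators we also need a quasi-compact version of them.

**Lemma 3.1.2.** *There are a quasi-compact open $N_1\subseteq N$ and closed subsets $Z_1^\pm\supseteq Z^\pm\cap N_1$ of $N_1$, with quasi-compact complements, such that for every deep $t$ we have an inclusion*
$$p_2^{-1}(Z^+)\cap p_1^{-1}(Z^-)\ \subseteq\ p_2^{-1}(Z_1^+)\cap p_1^{-1}(Z_1^-)$$
*of closed subsets of $Y_t$.*

*Proof.* The set $Q=\bar A_{s+1/2}\cap\bar B_{s-1/2}$ is closed in $S$ and contained in $N$. Choose a quasi-compact open $N_1$ with $Q\subseteq N_1\subseteq N$.

The set $N_1\setminus B_{s-1/2}$ is quasi-compact and does not meet $Z^+$. Cover it by finitely many quasi-compact opens of $N_1\setminus Z^+$, and let $Z_1^+$ be the complement of their union in $N_1$. Then $Z_1^+\subseteq B_{s-1/2}$. In the same way, choose $Z_1^-\subseteq A_{s+1/2}$.

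Let $y$ lie in the closure of either of the two sets in the statement. Then $p_2(y)\in\bar A_s\cap\bar B_{s-1/2}$ and $p_1(y)\in\bar A_{s+1/2}\cap\bar B_{s-1}$. By Lemma 3.1.1, both points lie in $Q$, and hence in $N_1$. All the assertions follow, since $Z^\pm$ is closed in $N$ and $Z_1^\pm$ is closed in $N_1$. ∎

### 3.2. Sheaves and Hecke operators

We treat two cases together.

- **(a)** The weight $\nu$ is $F$-valued and $n$-analytic, $b=0$, $\mathcal V=\mathcal V_\nu^{n-an}$ and $\mathcal V'=\mathcal D_\nu^{n-an}$.
- **(b)** $n=1$, $\mathcal V=\mathcal V_\kappa$ and $\mathcal V'=\mathcal V_\kappa^\vee\otimes\Omega^d_S(\log D)$.

We take $s\ge n+2$, so that these sheaves are defined on $N$. There is a pairing $\mathcal V\otimes\mathcal V'\to\Omega^d_S(\log D)$. Let $(\mathcal F,\mathcal F')$ be either $(\mathcal V(-D),\mathcal V')$ or $(\mathcal V,\mathcal V'(-D))$.

The sheaves $\mathcal V$, $\mathcal V'$ and $\Omega^1_S(\log D)$ are attached to reductions of the de Rham torsor to subgroups of the affinoid group $\mathcal M^c_\mu$, acting by isometries on Banach spaces [BP1, §§4.6, 6.3]. For $\Omega_S^1(\log D)$ the reduction exists over all of $S$. Their fibres at rank one points are therefore normed. Sections have locally bounded norm, and the pairing has norm $\le1$. Write $\mathcal F^+$ and $\mathcal F'^+$ for the subsheaves of sections of norm $\le1$ everywhere. Then $\mathcal F=\mathcal F^+[1/p]$ and $\mathcal F'=\mathcal F'^+[1/p]$ as sheaves.

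Over $p_1^{-1}(N)\cap p_2^{-1}(N)$ there is a map $\phi_t:p_2^\star\mathcal V\to p_1^\star\mathcal V$ of norm $\le1$ on all fibres. In case (a) it is the map of [BP1, Lemma 6.3.10], which is a pullback of functions. In case (b) it is the usual isomorphism divided by $(w^{-1}w_{0,M}\kappa)(t)$, and the bound is [BP1, Lemma 5.9.9]. Put
$$\eta_w=\rho+w^{-1}w_{0,M}\rho=\sum_{\alpha\in\Phi^+\cap\, w^{-1}\Phi^{+,M}}\alpha,\qquad U_t=\eta_w(t)^{-1}\,\mathrm{Tr}_{p_1}\circ\phi_t\circ p_2^\star.$$
The second expression for $\eta_w$ holds because $w_{0,M}\Phi^+=-\Phi_M^+\sqcup\Phi^{+,M}$ and $w^{-1}\Phi_M^+\subseteq\Phi^+$.

For deep $t$, the operator $U_t$ acts on $H^i_{Z^+}(N,\mathcal F)$. Indeed, Lemma 3.1.1 shows that $p_2^{-1}(Z^+)\cap p_1^{-1}(N)$ is closed in $p_1^{-1}(N)$ and that $p_1$ maps it into $Z^+$.

In case (b) we have $U_t=\sigma_w(\kappa)(t)^{-1}[K_ptK_p]$. In case (a), $U_t$ is the normalized action of $t$. (The factor $\eta_w(t)^{-1}$ is the one for which $T(\mathbb Z_p)$ acts by $\nu$ and (II) is equivariant. In [BP1, §6.3.9] it is printed with the opposite sign on the summand $\rho$.)

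We use the following facts from [BP1, §§5.4, 5.7, 6.4, 6.7]. Fix $t_0\in T^{++}$. Take $s$ large, then $m$ large, and let $t$ be a sufficiently high power of $t_0$. Then $U_t^k=U_{t^k}$, and the cohomology we want to bound is the finite slope part of $H^i_{Z^+}(N,\mathcal F)$, or in case (b) a direct summand of it. The pairing
$$H^i_{Z^+}(N,\mathcal F)\times H^{d-i}_{Z^-}(N,\mathcal F')\xrightarrow{\ \cup\ }H^d_{Z^+\cap Z^-}(S,\Omega_S^d)\to H^d(S,\Omega_S^d)\xrightarrow{\mathrm{tr}_S}F$$
is non-degenerate on finite slope parts. We denote it by $\langle\ ,\ \rangle$.

### 3.3. The different of a Hecke correspondence

The maps $p_1$ and $p_2$ are log étale. We identify both $p_1^\star\Omega^1_S(\log D)$ and $p_2^\star\Omega^1_S(\log D)$ with the sheaf of logarithmic differentials of $Y_t$.

**Lemma 3.3.1.** *There is an integer $c$, independent of $t$, with the following property. Let $y\in p_1^{-1}(N)\cap p_2^{-1}(N)$ be divisorial, and let $\theta$ be an element of norm $\le1$ in the fibre of $\Omega^d_S(\log D)$ at $p_1(y)$. Then*
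$$p^{cd}\,\eta_w(t)^{-1}\,p_1^\star\theta\in\textstyle\bigwedge^d\Lambda_y.$$

*Proof.* For a rank one point $x\in S$, let $\mathcal L_x$ be the unit ball in the fibre of $\Omega_S^1(\log D)$. Zariski locally, this bundle has a basis $df_1/f_1,\dots,df_d/f_d$ with $f_j$ rational functions. On a quasi-compact open where such a basis is defined, the lattice it spans and $\mathcal L_x$ are commensurable, uniformly in $x$. Finitely many such opens cover $S$. So there is $c$ with $p^c\mathcal L_x\subseteq\Lambda_x$ for all divisorial $x\in S$. By (2.1),
$$p^c\big(p_1^\star\mathcal L_{p_1(y)}+p_2^\star\mathcal L_{p_2(y)}\big)\subseteq\Lambda_y.$$

The Kodaira–Spencer isomorphism is Hecke equivariant. It identifies $\Omega_S^1(\log D)$ with the automorphic bundle attached to the representation of $M$ with weights $-\beta$, for $\beta\in\Phi^{+,M}$. By [BP1, Proposition 4.6.19], the isomorphism between the two pullbacks of the de Rham torsor is given at $y$, in suitable integral trivializations, by $wtw^{-1}$. Hence $p_1^\star\mathcal L_{p_1(y)}$ has a basis $(e_\beta)$ such that the vectors $(w^{-1}\beta)(t)^{-1}e_\beta$ form a basis of $p_2^\star\mathcal L_{p_2(y)}$.

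For each $\beta$, take the vector $(w^{-1}\beta)(t)^{-1}e_\beta$ if $w^{-1}\beta>0$, and take $e_\beta$ otherwise. All these vectors lie in $p^{-c}\Lambda_y$, and their exterior product is $\eta_w(t)^{-1}\bigwedge_\beta e_\beta$. ∎

### 3.4. Matrix coefficients

**Proposition 3.4.1.** *Let $x\in H^i_{Z^+}(N,\mathcal F)$ and $x'\in H^{d-i}_{Z^-}(N,\mathcal F')$. Then the numbers $\langle U_tx,x'\rangle$ are bounded as $t$ runs through the deep elements.*

*Proof.* On $p_1^{-1}(N)\cap p_2^{-1}(N)$, consider the pairing
$$\beta_t:p_2^{-1}\mathcal F\otimes p_1^{-1}\mathcal F'\to\Omega^d_{Y_t},\qquad f\otimes f'\mapsto\eta_w(t)^{-1}(\phi_tp_2^\star f,\ p_1^\star f').$$
Its values have no poles, because one of the two factors vanishes along the boundary. On forms of top degree, $\mathrm{Tr}_{p_1}$ is the trace of Grothendieck duality, as can be checked over the interior. So $\mathrm{tr}_S\circ\mathrm{Tr}_{p_1}=\mathrm{tr}_{Y_t}$, and the projection formula gives
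$$\langle U_tx,x'\rangle=\mathrm{tr}_{Y_t}\,\beta_t(p_2^{-1}x\cup p_1^{-1}x').\tag{3.1}$$

Let $x_1\in H^i_{Z_1^+}(N_1,\mathcal F)$ and $x_1'\in H^{d-i}_{Z_1^-}(N_1,\mathcal F')$ be obtained by restricting to $N_1$ and enlarging supports. Cup products commute with these operations. By Lemma 3.1.2, we may replace $x,x'$ by $x_1,x_1'$ on the right side of (3.1).

The spaces $N_1$ and $N_1\setminus Z_1^\pm$ are quasi-compact and quasi-separated, so cohomology with support in $Z_1^\pm$ commutes with inverting $p$. After multiplying $x$ and $x'$ by a power of $p$ which does not depend on $t$, we may therefore assume that $x_1$ and $x_1'$ lift to the cohomology of $\mathcal F^+$ and $\mathcal F'^+$.

By Lemma 3.3.1 and the bound on $\phi_t$, the map $p^{cd}\beta_t$ sends $p_2^{-1}\mathcal F^+\otimes p_1^{-1}\mathcal F'^+$ into $\omega^\circ_{Y_t}$. The cup product of the lifts is supported on a closed subset of $Y_t$, so it defines a class in $H^d(Y_t,\omega^\circ_{Y_t})$. Proposition 2.1.1 now gives $p^{cd}\langle U_tx,x'\rangle\in\mathcal O_F$. ∎

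**Corollary 3.4.2.** *Theorem 1.2.1(1) holds when $\nu$ takes values in a finite extension of $\mathbb Q_p$. The inequality of Theorem 1.2.2 holds.*

*Proof.* Let $\lambda$ be a character of the normalized action on the finite slope part. Let $t_0\in T^{++}$, and let $t$ be a power of $t_0$ as in §3.2. After enlarging $F$, choose an eigenvector $x$ for $\lambda$ and a class $x'$ with $\langle x,x'\rangle\ne0$. The sequence
$$\lambda(t)^k\langle x,x'\rangle=\langle U_{t^k}x,x'\rangle$$
is bounded, so $v(\lambda(t_0))\ge0$. For $t_1\in T^+$, apply this to $t_0t_1^k$ and let $k\to\infty$ to get $v(\lambda(t_1))\ge0$. ∎

## 4. $p$-adic families

### 4.1. The ordinary locus

We recall the construction of [BP1, §6.9]. The locally analytic cohomologies in the universal weight $\nu^{un}$ are direct images of coherent sheaves on a spectral variety $\mathcal Z$. This includes all $w$, all degrees, both signs, and the cuspidal variants; in the "$-$" theory, $t$ is made to act through $t^{-1}$. The variety $\mathcal Z$ is the union of their supports. It is Zariski closed in the space $\mathcal W\times(\mathbb G_m^{an})^r$ of characters of $T(\mathbb Q_p)$, and $\mathcal E\to\mathcal Z$ is finite.

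There are spectral sequences [BP1, Theorem 6.5.2]
$$\mathrm{Tor}_{-a}\big(H^b_{w,an}(K^p,\nu^{un}),k(\nu)\big)\Rightarrow H^{a+b}_{w,an}(K^p,\nu),\tag{4.1}$$
and likewise for the variants. They show that the fibre of $\mathcal Z$ over $\nu$ consists exactly of the characters occurring in weight $\nu$. To see that a given point of the fibre does occur, use the largest $b$ for which it lies in the support.

*Proof of Theorem 1.2.1(1).* Let $t\in T^+$. By Corollary 3.4.2 and duality, $|t|\le1$ at every classical point of $\mathcal Z$. By the maximum principle, $t\in\mathcal O^+(\mathcal Z)$. So the inequality holds at all $\mathbb C_p$-points too. ∎

Lemma 2.2.1 now shows that $\{|t|=1\}$ is open and closed in $\mathcal Z$ for each $t\in T^+$. If $t\in T^{++}$, this locus is the ordinary locus $\mathcal Z^{ord}$, because every element of $T^+$ divides a power of $t$ in $T^+$.

Thus $\mathcal Z^{ord}$ is Zariski closed in $\mathcal W\times(\mathbb G_m^{an})^r$, and all $r$ coordinates have absolute value $1$ on it. Over an affinoid of $\mathcal W$ it is both affinoid and proper, hence finite. This proves Theorem 1.4.1, apart from surjectivity. It also shows that the ordinary summands of the cohomology sheaves are coherent on $\mathcal W$.

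### 4.2. Some combinatorics

**Lemma 4.2.1.**

1. *Let $u\in W_M$ with $u\ne1$. Then $\sigma_{w,u}(\kappa)>\sigma_w(\kappa)$. If $\ell(u)>1$, then $\sigma_{w,u}(\kappa)>\sigma_{w,u'}(\kappa)$ for some $u'\ne1$.*
2. *Assume that $\xi=-w^{-1}w_{0,M}(\kappa+\rho)$ is strictly dominant, and let $w'\in{}^MW\setminus\{w\}$. Then $\sigma_{w'}(\kappa)>\sigma_w(\kappa)$. If $\ell(w^{-1}w')>1$, then $\sigma_{w'}(\kappa)>\sigma_{w''}(\kappa)$ for some $w''\in{}^MW\setminus\{w\}$.*

*Proof.* If one applies the letters of a reduced word successively to a strictly dominant weight, each step subtracts a positive multiple of a simple root.

For (1), apply this to $M$, the weight $\kappa+\rho$ and a reduced word for $u$. Then use that $w^{-1}w_{0,M}$ maps $-\Phi_M^+$ into $\Phi^+$.

For (2), write $w^{-1}w'=r_1\cdots r_n$ as a reduced word. Then $\sigma_{w'}(\kappa)=\rho-r_n\cdots r_1\xi$. By [BP1, Lemma 5.11.7], all the partial products $wr_1\cdots r_j$ lie in ${}^MW$. We may therefore take $w''=wr_1$. ∎

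Combining the lemma with the lower bounds and the spectral sequences (I) and (II), we obtain:

**Corollary 4.2.2.** *The slope $\sigma_w(\kappa)$ part of $H_w^i(K^p,\kappa,\chi)$ is identified with the ordinary part of $H^i_{w,an}(K^p,\nu_1\chi)$. Under the hypothesis of Lemma 4.2.1(2), it is also identified with the slope $\sigma_w(\kappa)$ part of $H^i(K^p,\kappa,\chi)$, and all slopes of the latter are $\ge\sigma_w(\kappa)$. The same holds for cuspidal and interior cohomology.*

### 4.3. Deforming ordinary classes

**Proposition 4.3.1.** *Suppose that $\overline H^{\ell(w)}_{w,an}(K^p,\nu_0)$ contains an ordinary character, and let $\mathcal W_0$ be the connected component of $\nu_0$. Then $\mathcal W_0$ lies in the image of $\mathcal E^{ord}\cap\mathcal E_w^!$. For every $\nu\in\mathcal W_0$, both $H^{\ell(w)}_{w,an}(K^p,\nu,cusp)$ and $H^{\ell(w)}_{w,an}(K^p,\nu)$ contain an ordinary character.*

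*Proof.* By [BP1, Proposition 6.9.4], the sheaf $\overline H^{\ell(w)}_{w,an}(K^p,\nu^{un})$ is torsion free, and its fibre at $\nu_0$ surjects onto $\overline H^{\ell(w)}_{w,an}(K^p,\nu_0)$. Its ordinary summand is therefore coherent, torsion free and nonzero at $\nu_0$. So its support contains $\mathcal W_0$.

This sheaf is a quotient of the cuspidal cohomology sheaf in degree $\ell(w)$. Cuspidal cohomology vanishes in higher degrees, so by (4.1) the fibre of the cuspidal sheaf at $\nu$ is $H^{\ell(w)}_{w,an}(K^p,\nu,cusp)$. This proves the cuspidal assertion.

The maps from cuspidal to non-cuspidal cohomology in the "$+$" and "$-$" theories are adjoint. Our hypothesis therefore also holds in the "$-$" theory, in degree $d-\ell(w)$. The same argument gives ordinary cuspidal classes in that theory for all $\nu\in\mathcal W_0$. Duality then gives the non-cuspidal assertion. ∎

## 5. Existence of ordinary classes

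### 5.1. Statement and first reductions

Fix $w$ and put $\kappa=-w_{0,M}w\rho-\rho$. Then $\sigma_w(\kappa)=0$, and the hypothesis of Lemma 4.2.1(2) holds with $\xi=\rho$. The weight $\kappa$ lies in the root lattice, so it makes sense for every central quotient of $G$. Fix an isomorphism $\overline F\simeq\mathbb C$ over the reflex field, and consider the admissible representation
$$\overline H^i(G)=\varinjlim_K\overline H^i(K,\kappa)\otimes_F\mathbb C$$
of $G(\mathbb A_f)$. Here we take the full interior coherent cohomology, with no finite slope condition. By Corollary 4.2.2, all its slopes are $\ge0$, and the slope $0$ can occur only for $i=\ell(w)$.

Let $U$ be the unipotent radical of $B$ and $\delta_B$ the modulus character. For an admissible representation $V$ of $G(\mathbb Q_p)$, the finite slope part of $V^{K_{p,b,b}}$ is isomorphic to $(V_U\otimes\delta_B^{-1})^{T_b}$, where $T_b=T(\mathbb Q_p)\cap K_{p,b,b}$ [Ca, §4.1]. We call a smooth representation $V$ *$\chi$-ordinary* if $V_U\otimes\delta_B^{-1}$ contains an ordinary character whose restriction to $T(\mathbb Z_p)$ is $\chi$. The Steinberg representation has Jacquet module $\delta_B$, so it is $1$-ordinary.

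Fix a prime $q\ne p$ at which $G$ splits. Let $e$ be the idempotent of the Bernstein centre of $G(\mathbb Q_q)$ which projects onto the supercuspidal part [Be]. On $K_q$-fixed vectors it acts through an element $e_{K_q}$ of the Hecke algebra. This element has rational values, because it is invariant under $\mathrm{Aut}(\mathbb C)$.

**Proposition 5.1.1.** *For every finite order character $\chi$ of $T^c(\mathbb Z_p)$, the representation $e\overline H^{\ell(w)}(G)$ is $\chi$-ordinary.*

Suppose first that $G=G^c$. Let $A_\infty$ be the identity component of the real points of the maximal $\mathbb Q$-split central torus, and put $[G]=G(\mathbb Q)A_\infty\backslash G(\mathbb A)$. By [Ha, Theorem 2.7], harmonic cusp forms inject into interior cohomology, and every interior class is represented by a square integrable harmonic automorphic form. A form in the image of $e$ is cuspidal, since its constant terms factor through Jacquet modules at $q$. Therefore
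$$e\overline H^i(G)=\bigoplus_{\pi\subseteq L^2_{cusp}([G])}H^i(\mathfrak p,K_\infty;\pi_\infty\otimes V_\kappa)\otimes e\pi_f,\tag{5.1}$$
where $\pi$ is counted with multiplicity. Here $K_\infty$ is the stabilizer of a point of $X$, and $\mathfrak p$ is the associated parabolic subalgebra.

**Lemma 5.1.2.** *Let $G'$ be $G^c$ or $G^{ad}$. If $e\overline H^i(G')$ is $\chi'$-ordinary, then $e\overline H^i(G)$ is $\chi$-ordinary, where $\chi$ is the pullback of $\chi'$.*

*Proof.* By (5.1), $e\overline H^i(G')$ has an irreducible summand $\pi'_f$ with $\pi'_p$ $\chi'$-ordinary. The group $G'(\mathbb A_f)$ acts transitively on the connected components of its Shimura tower. So some class in $\pi_f'$ is nonzero on a component in the image of the Shimura variety of $G$.

For compatible cone decompositions, the map of compactified Shimura varieties is finite [BP1, §4.4]. By the trace map, pullback from such a component is injective. We obtain a nonzero $G(\mathbb A_f)$-map $\pi'_f\to\overline H^i(G)$. It lands in $e\overline H^i(G)$, since $\pi'_q$ remains supercuspidal on $G(\mathbb Q_q)$.

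The image of $G(\mathbb Q_p)$ in $G'(\mathbb Q_p)$ is open, normal and of finite index. Together with the torus $T'(\mathbb Q_p)$ it generates $G'(\mathbb Q_p)$, by density of the big cell. Hence $\pi'_p$ restricts to a finite sum of irreducible representations of $G(\mathbb Q_p)$ which are conjugate under $T'(\mathbb Q_p)$. They have isomorphic Jacquet modules, so all of them are $\chi$-ordinary. The same is then true of every nonzero quotient of $\pi_f'$. ∎

**Lemma 5.1.3.** *Proposition 5.1.1 holds for $\chi=1$.*

*Proof.* By Lemma 5.1.2 we may assume that $G$ is adjoint. There is a discrete series representation $\pi_\infty$ with $H^{\ell(w)}(\mathfrak p,K_\infty;\pi_\infty\otimes V_\kappa)\ne0$ [Ha, §3].

Clozel's theorem [Cl, Theorem 1B] provides cuspidal automorphic representations of a semisimple group with prescribed discrete series components at finitely many places, including $\infty$, and a prescribed supercuspidal component at one further place. Prescribe $\pi_\infty$ at $\infty$, the Steinberg representation at $p$, and a supercuspidal representation at $q$. Now apply (5.1). ∎

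### 5.2. Lefschetz numbers

In this subsection $G=G^c$. Let $\mathrm{inv}=(I_1,\dots,I_r)$ be a tuple of generators of the $\mathbb Q$-algebra of conjugation invariant regular functions on $G$. For an element $h=e_{K_q}\otimes h^q$ of the Hecke algebra of $G(\mathbb A_f)$, put
$$\mathrm{Lef}(h)=\sum_i(-1)^i\,\mathrm{tr}\big(h\mid\overline H^i(G)\big).$$

**Lemma 5.2.1.** *For every compact set $\Omega\subseteq G(\mathbb A_f)$ there is a finite set $\Xi\subseteq\mathbb Q^r$ with the following property. If $h=e_{K_q}\otimes h^q$ is supported in $\Omega$ and vanishes on $\mathrm{inv}^{-1}(\Xi)$, then $\mathrm{Lef}(h)=0$.*

*Proof.* There is $f_\infty\in C_c^\infty(G(\mathbb R)/A_\infty)$ such that
$$\mathrm{tr}\,\pi_\infty(f_\infty)=\sum_i(-1)^i\dim H^i(\mathfrak p,K_\infty;\pi_\infty\otimes V_\kappa)$$
for every irreducible unitary $\pi_\infty$; compare [La]. We recall the construction. Let $\square$ be the Dolbeault Laplacian of $\mathcal V_\kappa$ on $X$. Let $\varphi$ be an even Schwartz function with $\varphi(0)=1$ and compactly supported Fourier transform. By finite propagation speed, $\varphi(\sqrt\square)$ is convolution with a smooth compactly supported matrix valued function. Take $f_\infty$ to be its supertrace. On the complex computing the cohomology above, $\square$ acts by a scalar, and the complex is acyclic unless that scalar is $0$. The formula follows.

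Let $f=f_\infty\otimes h$. The operator $R(f)$ on $L^2([G])$ factors through the cuspidal subspace. It is therefore of trace class, and its trace is the integral of its kernel over the diagonal, as in the simple trace formula [DKV, §A.1]. By (5.1),
$$\mathrm{Lef}(h)=\mathrm{tr}\,R(f)=\int_{[G]}\sum_{\gamma\in G(\mathbb Q)}f(g^{-1}\gamma g)\,dg.$$
The elements $g^{-1}\gamma g$ lie in $G(\mathbb A)^1\simeq G(\mathbb A)/A_\infty$. The intersection of $\mathrm{supp}(f_\infty)\times\Omega$ with $G(\mathbb A)^1$ is compact, so its image under $\mathrm{inv}$ meets $\mathbb Q^r$ in a finite set $\Xi$. If $h$ vanishes on $\mathrm{inv}^{-1}(\Xi)$, every term of the sum is zero. ∎

Fix $b\ge1$ and put $J=K_{p,b,b}$ and $\Delta=T(\mathbb Z_p)/T_b$. Recall that $J$ is defined using a split reductive model of $G$ over $\mathcal O_F$: it consists of the integral elements of $G(\mathbb Q_p)$ which lie in $U$ modulo $p^b$.

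**Lemma 5.2.2.** *Let $t\in T(\mathbb Q_p)$ satisfy $v(\alpha(t))\ge b$ for all $\alpha\in\Phi^+$. Then the sets $\mathrm{inv}(J\tau tJ)$, for $\tau\in\Delta$, are pairwise disjoint.*

*Proof.* Let $V$ be a $G$-stable lattice in the irreducible representation with lowest weight $\theta$. Modulo $p^b$, the operator $\theta(t)^{-1}t$ is the projector $P$ onto the lowest weight line. For $k\in J$ we have $PkP\equiv P$ modulo $p^b$. So for $g=k_1\tau tk_2$ with $k_1,k_2\in J$,
$$\theta(t)^{-1}\mathrm{tr}(g\mid V)=\theta(t)^{-1}\mathrm{tr}(k_2k_1\tau t\mid V)\equiv\theta(\tau)\pmod{p^b}.$$
Thus $\mathrm{inv}(g)$ determines $\theta(\tau)$ modulo $p^b$ for every antidominant $\theta$. These weights generate $X^\star(T)$, so $\mathrm{inv}(g)$ determines $\tau\in\Delta$. ∎

### 5.3. Proof of Proposition 5.1.1

Extend $\chi$ to the maximal compact subgroup of $T^c(\mathbb Q_p)$. By Lemma 5.1.2 we may then assume $G=G^c$. We may also assume that $\chi$ is $F$-valued. Choose $b$ so that $\chi$ factors through $\Delta$, and choose $t$ as in Lemma 5.2.2. Put $U_t=[JtJ]$.

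By Lemma 5.1.3 there is a tame level $K^p=\prod_{l\ne p}K_l$ such that $e\overline H^{\ell(w)}(G)^{K^p}$ is $1$-ordinary. For a character $\psi$ of $\Delta$ and $n\ge1$, put
$$h_{n,\psi}=\Big(\frac1{|\Delta|}\sum_{\tau\in\Delta}\psi(\tau)^{-1}[J\tau t^nJ]\Big)\otimes e_{K_q}\otimes\bigotimes_{l\ne p,q}[K_l].$$
At level $K^pJ$ it acts as $eU_t^n$ composed with the projector onto the nebentypus $\psi$. Its support $\Omega_n$ does not depend on $\psi$.

*Step 1: trivial nebentypus.* The eigenvalues of $U_t$ are integral. Let $n$ run through the sequence of factorials. Then the $n$-th power of an eigenvalue tends to $1$ if the eigenvalue is a unit, and to $0$ otherwise. Unit eigenvalues occur only in degree $\ell(w)$. Hence, $p$-adically,
$$\mathrm{Lef}(h_{n,1})\longrightarrow(-1)^{\ell(w)}\dim e\overline H^{\ell(w)}(K^p,\kappa,1)^{ord}\neq0.\tag{5.2}$$

*Step 2: moving the nebentypus to an auxiliary prime.* Fix an embedding $G\subseteq\mathrm{GL}_R$. Given $n$, let $\Xi$ be the finite set attached to $\Omega_n$ by Lemma 5.2.1. By Dirichlet's theorem there is a prime $l\neq q$ with $l\equiv1+p^2\pmod{p^3}$, so large that:

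- $K_l=G(\mathbb Q_l)\cap\mathrm{GL}_R(\mathbb Z_l)$;
- each $I_j$ is an $l$-integral polynomial in the matrix entries and $\det^{-1}$;
- the elements of $\Xi$ are $l$-integral and pairwise distinct modulo $l$.

Let $\bar K_l$ be the image of $K_l$ in $\mathrm{GL}_R(\mathbb F_l)$, and let $K^p(l)$ be the kernel of $K^p\to\bar K_l$. Since $v(l^j-1)=2+v(j)$, we have
$$v(|\bar K_l|)\le a:=2R+v(R!),$$
and $a$ does not depend on $n$.

Define a function $\varphi$ on $\bar K_l$ as follows. If $\mathrm{inv}(k)$ is congruent modulo $l$ to an element of $\Xi\cap\mathrm{inv}(J\tau t^nJ)$, put $\varphi(k)=\chi(\tau)$. If there is no such $\tau$, put $\varphi(k)=0$. This is well defined by Lemma 5.2.2 and the choice of $l$.

Let $h'_n(g)=\varphi(g_l)\,h_{n,\chi}(g)$. By construction, $h_n'$ and $h_{n,1}$ agree on $\mathrm{inv}^{-1}(\Xi)$. Lemma 5.2.1 gives
$$\mathrm{Lef}(h_{n,1})=\mathrm{Lef}(h'_n)=\frac1{|\bar K_l|}\sum_{k\in\bar K_l}\varphi(k)\sum_i(-1)^i\,\mathrm{tr}(kU_t^n\mid V_l^i),\tag{5.3}$$
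where $V^i_l$ is the nebentypus $\chi$ part of the $F$-vector space $e\overline H^i(K^p(l)J,\kappa)$.

*Step 3: conclusion.* Suppose that the proposition is false. Then for all $l$ and $i$, the nonzero eigenvalues of $U_t$ on $V_l^i$ have positive valuation.

Let $L=F^{ur}(\mu_{p^a})$. This field has finite ramification index and does not depend on $n$. Each $k\in\bar K_l$ commutes with $U_t$ and is diagonalizable over $L$. Apply Lemma 2.2.2 to $U_t$ on each eigenspace of $k$. From (5.3) we get
$$v(\mathrm{Lef}(h_{n,1}))\ge v(n)-c_L-a\qquad\text{for all }n.$$
So $\mathrm{Lef}(h_{n,1})\to0$ along the factorials, which contradicts (5.2). ∎

### 5.4. End of the proof of Theorems 1.2.1, 1.2.2 and 1.4.1

The space $\mathcal W$ has finitely many connected components, and each contains a finite order character $\chi$. Choose one such $\chi$ in each component. By Proposition 5.1.1, for each $w$ and each chosen $\chi$, there is a tame level at which the classical interior cohomology in weight $-w_{0,M}w\rho-\rho$ has an ordinary class of nebentypus $\chi$. Let $K_0^p$ be contained in all of these finitely many levels.

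Pullback to a deeper level is injective on coherent cohomology. So for $K^p\subseteq K_0^p$, Corollary 4.2.2 shows that $\overline H^{\ell(w)}_{w,an}(K^p,\chi)$ contains an ordinary character. Proposition 4.3.1 now gives Theorem 1.2.1(2) and the surjectivity in Theorem 1.4.1. The second assertion of Theorem 1.2.2 follows from Corollary 4.2.2. ∎

## 6. Small slopes and classicality

### 6.1. Proof of Theorem 1.3.1

If $\sigma$ satisfies one of the small slope conditions, then so does every slope $\le\sigma$. In such a slope, the lower bounds show that only the distinguished summand of $E_1$ can be nonzero. This proves the "if" statements at every tame level.

Now let $K^p\subseteq K^p_0$, and suppose that $\sigma$ does not satisfy $ss_{M,w}(\kappa)$. Choose $\sigma_0\le\sigma$ minimal among the slopes $\sigma_{w,u}(\kappa)$ with $u\ne1$. By Theorem 1.2.1, an element $u\ne1$ contributes to the slope $\sigma_0$ part of (II) if and only if $\sigma_{w,u}(\kappa)=\sigma_0$. By Lemma 4.2.1(1), such $u$ have length one. So only the columns $a=0,1$ can be nonzero, and the column $a=1$ is nonzero. Either $d_1\ne0$, or this column survives to $E_\infty$. In both cases classicality fails in slope $\sigma_0$.

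Next suppose that $\kappa+\rho$ is regular and that $\sigma$ does not satisfy $ss^M(\kappa)$. Choose $\sigma_0\le\sigma$ minimal among the slopes $\sigma_{w'}(\kappa)$ with $w'\ne w$. Let $\Sigma$ be the nonempty set of $w'$ with $\sigma_{w'}(\kappa)=\sigma_0$, and put $j=\ell(w)$. By Lemma 4.2.1(2), each $w'\in\Sigma$ has length $j\pm1$. By Theorem 1.2.2, the slope $\sigma_0$ part of (I) involves only $w$ and the elements of $\Sigma$, and each $w'\in\Sigma$ contributes a nonzero summand to $E_1^{\ell(w'),0}$.

Assume that classicality holds in slope $\sigma_0$. Then $d_1=0$, and the columns $j\pm1$ must cancel each other. This means that
$$d_2:E_1^{j-1,b}\to E_1^{j+1,b-1}$$
is an isomorphism for all $b$.

- In the cuspidal case, $E_1^{a,b}=0$ for $b>0$. So $E_1^{j+1,0}\simeq E_1^{j-1,1}=0$, and no element of $\Sigma$ has length $j+1$.
- In the non-cuspidal case, $E_1^{a,b}=0$ for $b<0$. So $E_1^{j-1,0}\simeq E_1^{j+1,-1}=0$, and no element of $\Sigma$ has length $j-1$.

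In either case one of the two columns vanishes, and hence so does the other. This contradicts $\Sigma\ne\emptyset$. ∎

### 6.2. The symplectic case

We justify Example 1.3.2. Here $w=1$ and $\chi=1$. The only element of length one in ${}^MW$ is the reflection $w_1$ in the long simple root $\alpha$, and
$$\sigma_{w_1}(\kappa)-\sigma_1(\kappa)=(k-g)\alpha.$$
The usual operator $U_p$ is $\sigma_1(\kappa)(t)^{-1}[K_ptK_p]$ for the minuscule element $t$, which has $v(\alpha(t))=1$. So a class of slope $\sigma_0=\sigma_{w_1}(\kappa)$ has $U_p$-slope $k-g$.

In slope $\sigma_0$, only the columns $0$ and $1$ of the cuspidal sequence (I) can be nonzero, and $E_1^{1,0}\ne0$ by Theorem 1.2.2. Let $\omega$ be the determinant of the Hodge bundle, which is nef and big. We have $\omega^k(-D)=\Omega^d_S\otimes\omega^{k-g-1}$, so $H^1(S,\omega^k(-D))=0$ for $k\ge g+2$ by Kawamata–Viehweg vanishing. Hence $d_1:E_1^{0,0}\to E_1^{1,0}$ is surjective. Any element of $E_1^{0,0}$ outside its kernel is an overconvergent cusp form of $U_p$-slope $k-g$ which is not a classical cusp form.
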